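\documentclass{article}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\DeclareMathOperator{\lrw}{lrw}
\DeclareMathOperator{\rw}{rw}
\DeclareMathOperator{\rk}{rk}
\begin{document}

\title{On linear rank-width and excluded trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Trees have unbounded linear rank-width, and linear rank-width does not increase
when one passes to a vertex-minor. Kant\'{e} and Kwon [European J. Combin. 74
(2018) 110--139] conjectured that trees are the only obstruction: for every
tree $T$, every graph of sufficiently large linear rank-width has a
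vertex-minor isomorphic to $T$. We prove this conjecture. For graphs of fixed
rank-width, the linear rank-width needed to force a complete binary tree is
polynomial in the height of the tree. The argument also applies to arbitrary
matroids of bounded branch-width, and it determines which minor-closed classes
of matroids representable over a finite field have bounded path-width.

\bigskip

Mathematics Subject Classification. 05C83, 05C50, 05B35
\end{abstract}

\section{Introduction}

We begin with the terminology needed to state the problem. Graphs are finite
and simple. If $X\subseteq V(G)$ then $G[X]$ is the subgraph induced by $X$. We
call $X$ \emph{connected} if $G[X]$ is nonempty and connected, and the
\emph{components} of $X$ are its maximal connected subsets. Two disjoint sets
of vertices are \emph{adjacent} if some edge joins them, and
\emph{anticomplete} if none does. The \emph{local complement} $G\ast v$ is
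obtained by toggling the adjacency of every pair of distinct neighbors of $v$.
A \emph{vertex-minor} of $G$ is an induced subgraph of a graph obtained from
$G$ by a sequence of local complementations. We write $T_{h}$ for the complete
binary tree of height $h$, so $T_{0}$ is a single vertex.

For disjoint $I,J\subseteq V(G)$, let $r(I,J)$ be the $GF(2)$-rank of the
$I\times J$ submatrix of the adjacency matrix. The \emph{cut-rank} of $X$ is
$\rho(X)=r(X,V(G)-X)$. The \emph{linear rank-width} $\lrw(G)$ is the least
$k\geq0$ for which $V(G)$ has an ordering whose initial segments all have
cut-rank at most $k$. A \emph{decomposition} of $G$ is obtained by dividing
$V(G)$ into two nonempty \emph{halves}, not necessarily of the same size,
dividing these in turn, and continuing until only singletons remain. All the
sets that arise, including $V(G)$, are the \emph{parts} of the decomposition.
The \emph{rank-width} $\rw(G)$ of Oum and Seymour \cite{OS} is the least $k$
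for which some decomposition has no part of cut-rank greater than $k$.

The subject of this paper is a dense analogue of the theorem of Robertson and
Seymour \cite{RS} that graphs with no minor isomorphic to a given tree have
bounded path-width. Adler and Kant\'{e} \cite{AK} showed that the linear
rank-width of a forest equals its path-width. Hence a class of bounded linear
rank-width must exclude some tree as a vertex-minor. Kant\'{e} and Kwon
\cite{KK} conjectured the converse; see the survey of Kim and Oum \cite{KO} for
the surrounding theory. Three lines of earlier work bear on the conjecture.

The first uses split decompositions. Kant\'{e} and Kwon proved their conjecture
for distance-hereditary graphs, which are the graphs of rank-width at most 1.
More generally they proved it for every class whose prime induced subgraphs
have bounded linear rank-width.

The second consists of theorems about neighboring parameters. Geelen, Kwon,
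McCarty and Wollan \cite{GKMW} proved that excluding a circle graph as a
vertex-minor bounds the rank-width. Kwon, McCarty, Oum and Wollan \cite{KMOW}
used this to prove that excluding a path bounds the rank-depth, which settles
the conjecture for paths. As every tree is a circle graph, \cite{GKMW} reduces
the general conjecture to graphs of bounded rank-width.

The third comes from logic. Boja\'{n}czyk and Ohlmann \cite{BO} proved that
every class of unbounded linear clique-width (equivalently, of unbounded linear
rank-width) yields all trees under some transduction in counting monadic
second-order logic. This is the strongest earlier result for general graphs
that we know of. It is a consequence of the conjecture, because Courcelle and
Oum \cite{CO} showed that vertex-minors can be produced by such a transduction.
However, transductions can do much more than take vertex-minors.

We prove the following three results, in which $h$ and $k$ are positive
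integers.

\begin{enumerate}
\item If $\rw(G)\leq k$ and
\[
\lrw(G)>15k^{2}\bigl((k+5)h\bigr)^{k+1}
\]
then $G$ has a vertex-minor isomorphic to $T_{h}$ (Theorem \ref{bounded}).

\item The conjecture of Kant\'{e} and Kwon is true (Theorem \ref{main}).

\item Let $\widehat{T}_{h}$ be obtained from $T_{h}$ by adding a vertex
adjacent to all the others. Every matroid of branch-width at most $k$ and
sufficiently large path-width has a minor isomorphic to the cycle matroid of
$\widehat{T}_{h}$ or to its dual (Theorem \ref{matroid}). For matroids
representable over a fixed finite field, the hypothesis on branch-width is not
needed (Corollary \ref{field}).
\end{enumerate}

Our detachment lemma can be phrased in terms of the
labeled local complementation that Traldi \cite{T}
introduced to study interlace polynomials. Each vertex carries one of three
labels $\phi,\chi,\psi$, corresponding to three ways of eliminating it, and the
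labels are permuted during local complementation so that a certain nullity is
preserved. In Section 2 we let a linear dependence choose the labels.
Eliminating vertices as their labels prescribe then detaches one chosen vertex
from a chosen set.

In Section 3 we find many disjoint sets of small cut-rank and large linear
rank-width. The obstacle to assembling them into a tree is that a vertex may
have neighbors in every set of large linear rank-width, however the rest of the
graph is locally complemented. In Section 4 we use the detachment lemma to show
that such vertices cannot be nested more than $k$ deep, so there is a
vertex-minor in which the obstacle is absent. In Section 5 we grow an induced
tree in that vertex-minor, one branching at a time. Section 6 contains the
theorems about graphs, and Section 7 those about matroids.

\textbf{Attributions}. The three ways of eliminating a vertex go back to
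Bouchet's isotropic systems \cite{B}, and Lemma \ref{detach} could also be
phrased in that language. We follow \cite{KMOW} in treating bounded rank-width
first and then invoking \cite{GKMW}. The idea of carrying a vertex-minor
argument over to arbitrary matroids through fundamental graphs was used for
branch-depth by Gollin, Hendrey, Mayhew and Oum \cite{GHMO}.

\section{Cut-rank and vertex labels}

\begin{definition}
\label{move}A \emph{move in} $D\subseteq V(G)$ is a local complementation at a
vertex of $D$. If $W$, $X$ and $\{v\}$ are disjoint, then $W$ \emph{spans} $v$
\emph{over} $X$ if $r(W\cup\{v\},X)=r(W,X)$.
\end{definition}

The phrase ``after moves in $D$'' refers to a suitable finite sequence of
moves, possibly empty. We usually keep the name $G$ for the resulting graph.

\begin{proposition}
\label{axioms}Ranks and moves have the following properties.

\begin{enumerate}
\item The number $r(I,J)=r(J,I)$ is the same in every induced subgraph that
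contains $I\cup J$. Also, $r(\{x\},\{y\})=1$ if and only if $x$ and $y$ are
neighbors.

\item For fixed $X$, the map $I\mapsto r(I,X)$ is the rank function of a
matroid on $V(G)-X$. If $W$ spans $v$ over $X$, then $W$ spans $v$ over every
subset of $X$.

\item If $D\subseteq S$ then $G$ and $G[S]$ admit the same moves in $D$, and
these moves commute with restriction to $S$.

\item Moves do not change the cut-rank of any set.
\end{enumerate}
\end{proposition}

\begin{proof}
The first three parts are immediate, and the fourth is well known \cite{O}. To
verify it for $G\ast u$, we may suppose by symmetry that $u\in X$. In the
$X\times(V(G)-X)$ submatrix, the move adds the row of $u$ to the rows of its
neighbors.
\end{proof}

It follows that $r$ is monotone and subadditive in each argument, that
$r(I,J)\leq|I|$, and that $r(I,J)=0$ precisely when $I$ and $J$ are
anticomplete. It also follows that the vertex-minor relation is transitive, and
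that neither $\rw$ nor $\lrw$ increases on passing to a vertex-minor.

We now recall the labels of \cite[Section 3]{T}. Given an assignment of
$\phi$, $\chi$ or $\psi$ to each vertex, delete the $\phi$ vertices and attach
loops to the $\psi$ vertices. Traldi showed that the nullity of the resulting
adjacency matrix is invariant under local complementation at $u$, provided that
$\phi$ and $\psi$ are exchanged at $u$, and $\chi$ and $\psi$ are exchanged at
the neighbors of $u$. Thus a $\psi$ vertex can be eliminated by complementing
there, and a $\chi$ vertex can be turned into a $\psi$ vertex by complementing
at a neighbor. In \cite{T} these operations give the terms of a recursion. The
next proof resembles a single branch of that recursion, selected by a null vector.

\begin{lemma}
\label{detach}Suppose $W$ spans $v$ over $X$. Then after moves in $W\cup X$,
the vertex $v$ has no neighbor in $X$.
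\end{lemma}

\begin{proof}
Let $A$ be the adjacency matrix. By hypothesis there is a set $S$ with
$v\in S\subseteq W\cup\{v\}$ and
\begin{equation}
\sum_{s\in S}A(s,x)=0\quad\text{for every }x\in X. \label{null}
\end{equation}
We use induction on $|S|$. If $S=\{v\}$ there is nothing to do. Otherwise,
label each vertex of $S$ with $\chi$ or $\psi$ according to whether it has an
even or an odd number of neighbors in $S$, and label the remaining vertices
$\phi$. (With these labels, the all-ones vector is a null vector of the looped
subgraph on $S$.) Choose $u\in S-\{v\}$. If $u$ has no neighbor in $X$, then
$S-\{u\}$ already satisfies (\ref{null}).

Suppose $u$ is labeled $\psi$, and let $A^{\prime}$ be the adjacency matrix of
$G\ast u$. For $x\in X$,
\[
\sum_{s\in S-\{u\}}A^{\prime}(s,x)=\sum_{s\in S-\{u\}}A(s,x)+A(u,x)\sum_{s\in
S-\{u\}}A(s,u)=A(u,x)+A(u,x)=0.
\]
Hence $S-\{u\}$ satisfies (\ref{null}) in $G\ast u$.

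Finally, suppose $u$ is labeled $\chi$ and has a neighbor $y\in X$. Local
complementation at $y$ adds $A(y,x)\sum_{s\in S}A(s,y)=0$ to the sum in
(\ref{null}), so (\ref{null}) still holds. It changes the parity of the number
of neighbors of $u$ in $S$ by $\sum_{s\in S-\{u\}}A(s,y)=A(u,y)=1$. So $u$ is
labeled $\psi$ in $G\ast y$, and the preceding paragraph applies.
\end{proof}

It is essential that the lemma makes no move at $v$, or at any other vertex
outside $W\cup X$.

Sections 3--5 use no facts about ranks and moves other than Proposition
\ref{axioms} and Lemma \ref{detach}, except for one step in which a triangle is
removed. This will allow us to repeat the argument for matroids.

\section{Sets of large width}

\begin{definition}
The \emph{width} of a set $X\subseteq V(G)$ is $w(X)=\lrw(G[X])$.
\end{definition}

\begin{lemma}
\label{width}Width has the following properties.

\begin{enumerate}
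\item Moves in $X$ do not change $w(X)$, and they keep $X$ connected if it is
connected.

\item An arbitrary sequence of moves changes $w(X)$ by at most $\rho(X)$.

\item If $Y$ is anticomplete to $D$, then moves in $D$ change neither the
neighbors of any vertex of $Y$ nor the width of any subset of $Y$.

\item Every component $C$ of a nonempty set $X$ has $\rho(C)\leq\rho(X)$, and
some component has $w(C)=w(X)$.

\item Adding one vertex to a set increases its width by at most 1.

\item Suppose $\emptyset=Z_{0}\subseteq Z_{1}\subseteq\dots\subseteq Z_{m}=X$,
with $r(Z_{i},X-Z_{i})\leq k$ and $w(Z_{i}-Z_{i-1})\leq c$ for $1\leq i\leq m$.
Then $w(X)\leq c+2k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Moves in $X$ preserve the cut-rank function of $G[X]$, which determines both
its linear rank-width and its components. This proves part 1.

If $S\subseteq X$ then $r(S,X-S)\leq\rho(S)\leq r(S,X-S)+\rho(X)$. Consider the
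minimum, over all orderings of $X$, of the largest value of $\rho$ on an
initial segment. This number lies between $w(X)$ and $w(X)+\rho(X)$, and it is
not changed by moves. Part 2 follows.

For part 3, let $y\in Y$. The cut-rank of $\{y\}$ in $G[D\cup\{y\}]$ remains 0,
so $y$ acquires no neighbor in $D$. For $x\notin D\cup\{y\}$, the adjacency of
$x$ and $y$ is then given by the cut-rank of $\{y\}$ in $G[D\cup\{x,y\}]$,
which does not change. For the width of $Y^{\prime}\subseteq Y$, apply part 2
in $G[D\cup Y^{\prime}]$.

In part 4 we have $\rho(C)=r(C,V(G)-X)\leq\rho(X)$, and we may order $X$ by
concatenating optimal orderings of its components. For part 5, put the new
vertex last.

For part 6, concatenate optimal orderings of the sets $D_{i}=Z_{i}-Z_{i-1}$.
An initial segment has the form $Z_{i-1}\cup S$, where $S$ is an initial
segment of $D_{i}$. Its cut-rank in $G[X]$ is at most
\[
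r(Z_{i-1},X-Z_{i-1})+r(S,D_{i}-S)+r(Z_{i},X-Z_{i}),
\]
which is at most $c+2k$.
\end{proof}

A set of small cut-rank interacts with the rest of the graph through a few
representative vertices.

\begin{lemma}
\label{reps}For every $D\subseteq V(G)$ there is a set $R\subseteq V(G)-D$ with
$|R|=\rho(D)$ such that the following statements hold, both in $G$ and after
any moves in $D$.

\begin{enumerate}
\item Every subset of $D$ has the same cut-rank in $G[D\cup R]$ as in $G$.

\item Every subset of $D$ that is anticomplete to $R$ is anticomplete to
$V(G)-D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ be a basis of the matroid with rank function $r(\cdot,D)$. The equality
$r(R,D)=\rho(D)$ survives moves in $D$, because its two sides are the cut-ranks
of $D$ in $G[D\cup R]$ and in $G$. So $R$ spans every other vertex of $V(G)-D$
over $D$, and hence over each $S\subseteq D$. Consequently
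$r(V(G)-S,S)=r((D-S)\cup R,S)$ and $r(V(G)-D,S)=r(R,S)$.
\end{proof}

From now on $k$ is a positive integer.

\begin{proposition}
\label{packing}Suppose $\rw(G)\leq k$, and let $b$ and $n$ be positive
integers. If $w(D)\geq b+2k(n+\rho(D))$, then $D$ has $n$ disjoint subsets,
each with width at least $b$ and cut-rank at most $k$ in $G$.
\end{proposition}

\begin{proof}
Take $R$ as in Lemma \ref{reps}, and fix a decomposition of $G[D\cup R]$ whose
parts have cut-rank at most $k$ in that graph. Call a part \emph{heavy} if its
width is at least $b$. Singletons are not heavy, and distinct minimal heavy
parts are disjoint.

We claim that a part $X$ containing at most $j$ minimal heavy parts has
$w(X)<b+2kj$. This is clear if $X$ is not heavy, and in particular if $j=0$. If
$X$ is heavy, start at $X$ and pass to the heavy half for as long as exactly
one half is heavy. We stop at a heavy part $X^{\prime}$ whose halves $X_{1}$
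and $X_{2}$ are both heavy or both not heavy. In either case each half contains
at most $j-1$ minimal heavy parts. The successive differences in the chain
\[
\emptyset\subset X_{1}\subset X^{\prime}\subseteq\dots\subseteq X
\]
are $X_{1}$, $X_{2}$ and parts that are not heavy. By induction they all have
width less than $b+2k(j-1)$, and the claim follows from part 6 of Lemma
\ref{width}.

As $w(D\cup R)\geq w(D)$, there are more than $n+|R|$ minimal heavy parts. At
least $n$ of them avoid $R$, and by Lemma \ref{reps} these have cut-rank at
most $k$ in $G$.
\end{proof}

Observe that the bound on the cut-ranks of the subsets does not depend on
$\rho(D)$.

\section{Persistent vertices}

\begin{definition}
\label{persistent}Let $b$ be a positive integer, let $v_{1},\dots,v_{m}$ be
distinct vertices of $G$, and let $D_{i}=V(G)-\{v_{1},\dots,v_{i}\}$. The
sequence is $b$\emph{-persistent} if the following holds for $1\leq i\leq m$:
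in every graph obtained from $G$ by moves in $D_{i}$, every subset of $D_{i}$
of width at least $b$ contains a neighbor of $v_{i}$. The set $D_{m}$ is the
\emph{remainder} of the sequence.
\end{definition}

The empty sequence is $b$-persistent, with remainder $V(G)$. The order of the
vertices matters, because a later vertex may be used in an attempt to detach an
earlier one. Lemma \ref{detach} shows that in a long sequence, some such
attempt succeeds.

\begin{proposition}
\label{short}If $\rw(G)\leq k$, then the remainder of a $b$-persistent sequence
of length $k+1$ has width less than $b+7k^{2}$.
\end{proposition}

\begin{proof}
Suppose not. The remainder has cut-rank at most $k+1$, and
$k+2k(k+2)\leq7k^{2}$. By Proposition \ref{packing}, the remainder contains a
set $X$ with $\rho(X)\leq k$ and $w(X)\geq b+k$. As
$r(\{v_{1},\dots,v_{k+1}\},X)\leq k$, there is an $i$ such that the possibly
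empty set $W=\{v_{i+1},\dots,v_{k+1}\}$ spans $v_{i}$ over $X$. By Lemma
\ref{detach}, after moves in $W\cup X\subseteq D_{i}$ the vertex $v_{i}$ has no
neighbor in $X$. By part 2 of Lemma \ref{width} we still have $w(X)\geq b$,
contrary to Definition \ref{persistent}.
\end{proof}

\begin{definition}
\label{loose}Let $b_{0}$ and $\Delta$ be positive integers. A graph $G$ is
$(b_{0},\Delta)$\emph{-loose} if it has this property. Whenever $H$ is a
vertex-minor of $G$, $v\in V(H)$, $b\geq b_{0}$ and $\lrw(H-v)\geq b+\Delta$,
after moves in $V(H)-\{v\}$ some subset of $V(H)-\{v\}$ of width at least $b$
contains no neighbor of $v$.
\end{definition}

Looseness is inherited by vertex-minors. If it fails in the remainder of a
persistent sequence, then the sequence can be lengthened.

\begin{lemma}
\label{extend}Suppose $v_{1},\dots,v_{m}$ is $b_{0}$-persistent in $G$, with
remainder $D$, and $G[D]$ is not $(b_{0},\Delta)$-loose. Then for some $b\geq
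b_{0}$, some vertex-minor of $G$ has a $b$-persistent sequence of length $m+1$
whose remainder has width at least $b+\Delta$.
\end{lemma}

\begin{proof}
Let $H$, $v$ and $b$ violate Definition \ref{loose} for $G[D]$. Perform in $G$
the moves in $D$ that produce $H$, and restrict the result to
$V(H)\cup\{v_{1},\dots,v_{m}\}$. Call this graph $G^{\prime}$. We claim that
$v_{1},\dots,v_{m},v$ is $b$-persistent in $G^{\prime}$.

The condition on $v$ holds by the choice of $H$, $v$ and $b$. For $i\leq m$,
any moves in $V(G^{\prime})-\{v_{1},\dots,v_{i}\}$ can be appended to the moves
already made in $G$, and all of these are moves in
$V(G)-\{v_{1},\dots,v_{i}\}$. As $b\geq b_{0}$, the condition on $v_{i}$ is
inherited from $G$. The new remainder induces $H-v$, so its width is at least
$b+\Delta$.
\end{proof}

\section{Loose graphs}

Throughout this section $G$ is a $(b_{0},\Delta)$-loose graph with
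$\rw(G)\leq k$, and we assume $\Delta\geq15k^{2}$ and $b\geq b_{0}$. These
assumptions are preserved by moves and by restriction.

\subsection{Capsules}

\begin{lemma}
\label{core}If $\rho(Y)\leq k$ and $w(Y)\geq b+k\Delta$, then after moves in
$Y$ there is a connected set $C\subseteq Y$ with $w(C)\geq b$ that is
anticomplete to $V(G)-Y$.
\end{lemma}

\begin{proof}
Let $R=\{u_{1},\dots,u_{j}\}$ be the set given by Lemma \ref{reps} for $Y$, so
that $j\leq k$. Put $C_{0}=Y$. For $i=1,\dots,j$ in turn, apply Definition
\ref{loose} to $G[C_{i-1}\cup\{u_{i}\}]$. After moves in $C_{i-1}$ we obtain a
set $C_{i}\subseteq C_{i-1}$ of width at least $b+(k-i)\Delta$ that contains no
neighbor of $u_{i}$. The vertices $u_{1},\dots,u_{i-1}$ have no neighbors in
$C_{i-1}$, and they acquire none during these moves. Hence $C_{j}$ is
anticomplete to $R$, and therefore to $V(G)-Y$. Let $C$ be a component of
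$C_{j}$ of largest width.
\end{proof}

\begin{definition}
A \emph{capsule} is a connected set $Y$ with $\rho(Y)\leq k$ that contains a
connected set $C$ such that $w(C)\geq b$ and $C$ is anticomplete to $V(G)-Y$.
We call $C$ a \emph{core} of $Y$.
\end{definition}

By part 3 of Lemma \ref{width}, a capsule that is anticomplete to $D$ is still
a capsule after any moves in $D$.

\begin{lemma}
\label{four}If $\rho(D)\leq2k$ and $w(D)\geq b+k\Delta+13k^{2}$, then after
moves in $D$ there are four disjoint capsules contained in $D$.
\end{lemma}

\begin{proof}
As $k+2k(4+2k)\leq13k^{2}$, Proposition \ref{packing} provides disjoint sets
$Y_{1},\dots,Y_{4}\subseteq D$ with cut-rank at most $k$ and width at least
$b+k\Delta+k$. No sequence of moves can reduce their widths below $b+k\Delta$.
We may therefore apply Lemma \ref{core} to each $Y_{i}$ in turn, obtaining
$C_{i}\subseteq Y_{i}$. Once $C_{i}$ is found it is anticomplete to the other
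sets $Y_{j}$, so later moves change neither its width nor the neighbors of its
vertices. At the end, the component of $Y_{i}$ that contains $C_{i}$ is a
capsule, by part 4 of Lemma \ref{width}.
\end{proof}

\subsection{Branching}

\begin{definition}
A connected set $X$ \emph{hangs from} a set $Z$ \emph{at} $z$ if $X$ and $Z$
are disjoint and $z$ is the one and only vertex of $Z$ with a neighbor in $X$.
\end{definition}

Suppose $X$ hangs from $Z$ at $z$, and $X^{\prime}$ is anticomplete to $X$.
During moves in $X$, every vertex of $(Z-\{z\})\cup X^{\prime}$ keeps its
neighbors. In particular the edges of $G[Z\cup X^{\prime}]$ do not change, and
neither do the widths of subsets of $X^{\prime}$. This allows us to work inside
a hanging set without disturbing what has already been built, and we do so
without further comment.

\begin{lemma}
\label{stem}Suppose $X$ hangs from $\{v\}$ and $w(X)\geq b+\Delta$. After moves
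in $X$ there are an induced path $P$ in $G[X\cup\{v\}]$, from $v$ to a vertex
$v^{\prime}\neq v$, and a subset of $X$ of width at least $b$ that hangs from
$P$ at $v^{\prime}$.
\end{lemma}

\begin{proof}
By Definition \ref{loose}, after moves in $X$ there is a set $X^{\prime
}\subseteq X$ of width at least $b$ with no neighbor of $v$. Passing to a
component, we may suppose $X^{\prime}$ is connected. The graph $G[X\cup\{v\}]$
is still connected. Take a shortest path in it from $v$ to $X^{\prime}$, and
remove the last vertex.
\end{proof}

The next proposition produces two hanging sets. It is not enough to have many
disjoint capsules, because they might be arranged in series, each one
separating $v$ from the next. The proof shows that a largest family of capsules
cannot be arranged in this way.

\begin{proposition}
\label{fork}Suppose $X$ hangs from $\{v\}$ and $w(X)\geq b+(k+1)\Delta$. After
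moves in $X$ there are a connected set $Z$ with $v\in Z\subseteq X\cup\{v\}$,
and two anticomplete subsets of $X$ of width at least $b$, each of which hangs
from $Z$.
\end{proposition}

\begin{proof}
We may assume $V(G)=X\cup\{v\}$, so $G$ is connected. Among all graphs
obtainable by moves in $X$, and all families of disjoint capsules contained in
$X$, choose a graph and a family $\mathcal{Y}$ with $|\mathcal{Y}|$ as large as
possible.

Case 1. Some connected set $Z^{\prime}$ containing $v$ is disjoint from, and
adjacent to, two members $Y_{1},Y_{2}$ of $\mathcal{Y}$.

Let $C_{i}$ be a core of $Y_{i}$, and take a shortest path from $Z^{\prime}$ to
$C_{i}$ in the connected graph $G[Z^{\prime}\cup Y_{i}]$. The path has an
interior vertex, because $C_{i}$ has no neighbor in $Z^{\prime}$. Its interior
vertices lie in $Y_{i}-C_{i}$, and only the last of them has a neighbor in
$C_{i}$. Let $Z$ consist of $Z^{\prime}$ and the interiors of both paths. As
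$C_{i}$ has no neighbor outside $Y_{i}$, the sets $C_{1}$ and $C_{2}$ are
anticomplete and both hang from $Z$.

Case 2. There is no such $Z^{\prime}$. We derive a contradiction by bounding
$w(X)$.

Call the components of $V(G)-\bigcup\mathcal{Y}$ \emph{free}. Let
$Z_{0}=\{v\}$, and let $Z_{1}$ be the free component containing $v$. We
construct connected sets $Z_{1}\subset Z_{2}\subset\dots\subset Z_{m}=V(G)$,
each a union of free components and members of $\mathcal{Y}$, such that every
edge leaving $Z_{i}$ ends in a member of $\mathcal{Y}$. The set $Z_{1}$ has
these properties. If $Z_{i}\neq V(G)$ then some edge leaves $Z_{i}$. As Case 1
does not hold, all such edges end in the same member $Y_{i}$ of $\mathcal{Y}$.
Let $Z_{i+1}$ be the union of $Z_{i}$, $Y_{i}$ and the free components adjacent
to $Y_{i}$. Distinct free components are anticomplete, so $Z_{i+1}$ has the
required properties.

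For $1\leq i<m$ we have $\rho(Z_{i})=r(Z_{i},Y_{i})\leq\rho(Y_{i})\leq k$. The
same bound holds trivially for $Z_{0}$ and $Z_{m}$. Hence each difference
$D_{i}=Z_{i}-Z_{i-1}$ is a subset of $X$ with
$\rho(D_{i})\leq\rho(Z_{i-1})+\rho(Z_{i})\leq2k$.

The members of $\mathcal{Y}$ are $Y_{1},\dots,Y_{m-1}$, and $Y_{j}\subseteq
D_{j+1}$. If $j\geq i$, an edge from $D_{i}$ to $Y_{j}$ leaves $Z_{i}$, so
$j=i$. If $j\leq i-2$, an edge from $Y_{j}$ to $D_{i}$ leaves $Z_{j+1}$ and
therefore ends in $Y_{j+1}$, so $j=i-2$. Thus every member of $\mathcal{Y}$
other than $Y_{i-2}$, $Y_{i-1}$ and $Y_{i}$ is anticomplete to $D_{i}$.

If $w(D_{i})\geq b+k\Delta+13k^{2}$ for some $i$, then Lemma \ref{four} gives
four disjoint capsules in $D_{i}$, after moves in $D_{i}$. The members of
$\mathcal{Y}$ that are anticomplete to $D_{i}$ remain capsules. We have lost at
most three capsules and gained four, contrary to the choice of $\mathcal{Y}$.
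So every $D_{i}$ has width less than $b+k\Delta+13k^{2}$. Applying part 6 of
Lemma \ref{width} to the sets $Z_{i}-\{v\}$, we obtain
\[
w(X)<b+k\Delta+13k^{2}+2k\leq b+(k+1)\Delta,
\]
contrary to hypothesis.
\end{proof}

A \emph{tripod} is a subdivision of the star $K_{1,3}$.

\begin{proposition}
\label{tripod}Suppose $X$ hangs from $\{v\}$ and $w(X)\geq b+(k+4)\Delta$.
After moves in $X$ there are an induced tripod $K$ in $G[X\cup\{v\}]$, with
leaves $v,v_{1},v_{2}$, and anticomplete sets $X_{1},X_{2}\subseteq X$ of width
at least $b$, such that $X_{i}$ hangs from $K$ at $v_{i}$.
\end{proposition}

\begin{proof}
Two applications of Lemma \ref{stem} give an induced path $P$ of length at
least 2, from $v$ to a vertex $v^{\prime}$, and a set of width at least
$b+(k+2)\Delta$ that hangs from $P$ at $v^{\prime}$. Apply Proposition
\ref{fork} to this set and $v^{\prime}$. We obtain a connected set $Z$
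containing $v^{\prime}$, and two anticomplete sets of width at least $b+\Delta$
that hang from $P\cup Z$ at vertices $z_{1},z_{2}\in Z$. Apply Lemma \ref{stem}
to each of these sets. This gives induced paths $P_{i}$ from $z_{i}$ to
$v_{i}\neq z_{i}$, and anticomplete sets $X_{1},X_{2}$ of width at least $b$.

The set $U$ of vertices in $P\cup Z\cup P_{1}\cup P_{2}$ is connected, and
$X_{i}$ hangs from $U$ at $v_{i}$. In $G[U]$ the vertices $v$, $v_{1}$ and
$v_{2}$ have degree 1, and the neighbor of $v$ has degree 2. In particular,
neither $v$ nor its neighbor lies on a triangle of $G[U]$.

Let $Q$ be a shortest path from $v_{1}$ to $v_{2}$ in $G[U]$; it avoids $v$.
Let $Q^{\prime}$ be a shortest path in $G[U]$ from $v$ to a vertex $q$ with a
neighbor on $Q$. Then $Q^{\prime}$ is disjoint from $Q$, no other vertex of
$Q^{\prime}$ has a neighbor on $Q$, and $q$ is not a neighbor of $v_{1}$ or
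$v_{2}$. Let $p_{1}$ and $p_{2}$ be the first and last neighbors of $q$ on $Q$.

If $p_{1}=p_{2}$, then the vertices of $Q\cup Q^{\prime}$ induce the required
tripod. If $p_{1}$ and $p_{2}$ are distinct and not neighbors, then $q\neq v$,
and we obtain a tripod with center $q$ by omitting the vertices of $Q$ between
$p_{1}$ and $p_{2}$.

In the remaining case $qp_{1}p_{2}$ is a triangle. Then $q$ is neither $v$ nor
the neighbor of $v$, so $q$ has a predecessor $q^{\prime}\neq v$ on
$Q^{\prime}$. Among the vertices of $Q\cup Q^{\prime}$, local complementation
at $q$ removes the edge $p_{1}p_{2}$ and creates the edges $q^{\prime}p_{1}$
and $q^{\prime}p_{2}$. Omitting $q$ leaves a tripod with center $q^{\prime}$.
This move does not affect $X_{1}$ or $X_{2}$, which contain no neighbor of $q$.
\end{proof}

\begin{corollary}
\label{grow}If $\lrw(G)>b_{0}+h(k+4)\Delta$, then some subdivision of $T_{h}$
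is a vertex-minor of $G$.
\end{corollary}

\begin{proof}
Choose a vertex $v$ in a component of $G$ of largest width. By parts 4 and 5 of
Lemma \ref{width}, there is a set $X$ that hangs from $\{v\}$ and has
$w(X)\geq b_{0}+h(k+4)\Delta$. We show by induction on $h$ that for every such
pair $(v,X)$, after moves in $X$ there is an induced tree in $G[X\cup\{v\}]$
consisting of a subdivision of $T_{h}$ and an additional path, of positive
length, from its root to $v$.

For $h=0$, take an edge from $v$ to $X$. For $h>0$, apply Proposition
\ref{tripod} with $b=b_{0}+(h-1)(k+4)\Delta$, and then apply the inductive
hypothesis to $(v_{1},X_{1})$ and $(v_{2},X_{2})$. The union of the two
resulting trees with $K$ is an induced tree of the required kind, whose root is
the center of $K$.
\end{proof}

\section{Excluded trees}

\begin{theorem}
\label{bounded}Let $h$ and $k$ be positive integers. If $\rw(G)\leq k$ and
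\[
\lrw(G)>15k^{2}\bigl((k+5)h\bigr)^{k+1},
\]
then some subdivision of $T_{h}$ is a vertex-minor of $G$. Consequently $G$ has
a vertex-minor isomorphic to $T_{h}$.
\end{theorem}

\begin{proof}
For $0\leq m\leq k+1$, let $\Delta_{m}=15k^{2}((k+5)h)^{k+1-m}$. Call $m$
\emph{attained} if, for some $b\geq1$, some vertex-minor of $G$ has a
$b$-persistent sequence of length $m$ whose remainder has width at least
$b+\Delta_{m}$. By hypothesis $0$ is attained, with $b=1$. By Proposition
\ref{short}, $k+1$ is not attained.

Choose $m\leq k$ so that $m$ is attained and $m+1$ is not. Take $b$ and a
sequence showing that $m$ is attained, and let $H$ be the graph induced by its
remainder. By Lemma \ref{extend}, $H$ is $(b,\Delta_{m+1})$-loose. Moreover
$\rw(H)\leq k$, $\Delta_{m+1}\geq15k^{2}$, and
\[
\lrw(H)\geq b+\Delta_{m}>b+h(k+4)\Delta_{m+1}.
\]
Corollary \ref{grow} provides a subdivision of $T_{h}$.

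For the last assertion, observe that a vertex of degree 2 in a tree can be
suppressed by complementing there and then deleting it.
\end{proof}

The following standard observation shows that binary trees are all we need.

\begin{lemma}
\label{forests}Every forest is isomorphic to a vertex-minor of some $T_{h}$.
\end{lemma}

\begin{proof}
Every forest is an induced subgraph of a tree, so consider a tree $T$. Suppose
a vertex $x$ has degree at least 4, and let $n_{1},n_{2}$ be two of its
neighbors. Form a tree $T^{\prime}$ by removing the edges $xn_{1}$ and
$xn_{2}$, and adding new vertices $y,z$ with edges $xy$, $yz$, $zn_{1}$ and
$zn_{2}$. Deleting $y$ and $z$ from $T^{\prime}\ast y\ast z\ast y$ recovers
$T$. Repeating this step, we see that $T$ is a vertex-minor of a tree of
maximum degree at most 3. When rooted at a leaf, such a tree embeds as an
induced subgraph of some $T_{h}$.
\end{proof}

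To remove the hypothesis on rank-width we use the grid theorem for
vertex-minors. A \emph{circle graph} is the intersection graph of a set of
chords of a circle.

\begin{theorem}
\label{grid}(Geelen, Kwon, McCarty and Wollan \cite{GKMW}) For every circle
graph $H$ there is a $k$ such that every graph with no vertex-minor isomorphic
to $H$ has rank-width at most $k$.
\end{theorem}

\begin{theorem}
\label{main}For every forest $F$ there is an integer $\ell$ such that every
graph of linear rank-width greater than $\ell$ has a vertex-minor isomorphic to
$F$.
\end{theorem}

\begin{proof}
Forests are circle graphs, because a pendant vertex may be added by drawing a
short chord around one end of an existing chord. Take $k\geq1$ from Theorem
\ref{grid} and $h\geq1$ from Lemma \ref{forests}. A graph with no vertex-minor
isomorphic to $F$ has rank-width at most $k$ and no vertex-minor isomorphic to
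$T_{h}$. Theorem \ref{bounded} bounds its linear rank-width.
\end{proof}

As trees have unbounded linear rank-width \cite{AK}, we obtain a
characterization.

\begin{corollary}
A class of graphs closed under isomorphism and vertex-minors has bounded linear
rank-width if and only if it does not contain every tree.
\end{corollary}

\section{Matroids}

Let $M$ be a matroid on $E$ with rank function $\rk$; it need not be
representable. Its connectivity function is
\[
\lambda(X)=\rk(X)+\rk(E-X)-\rk(E).
\]
The \emph{branch-width} and \emph{path-width} of $M$ are defined like
rank-width and linear rank-width, with $\lambda$ in place of $\rho$. (Some
authors add 1 to both.)

\subsection{Fundamental graphs}

Fix a basis $B$, and let $B^{\ast}=E-B$. The \emph{fundamental graph} of
$(M,B)$ is the bipartite graph on $E$ in which $x\in B$ and $y\in B^{\ast}$ are
neighbors if and only if $(B-\{x\})\cup\{y\}$ is a basis. We reinterpret the
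terms of Section 2 for the pair $(M,B)$ as follows.

Neighbors, paths and connected sets are those of the fundamental graph. The
restriction of $(M,B)$ to $S$, which takes the place of $G[S]$, is the minor
$M/(B-S)\backslash(B^{\ast}-S)$ with the basis $B\cap S$. A move in $D$
replaces $B$ by any basis that agrees with $B$ outside $D$. A vertex-minor is
thus a minor of $M$ equipped with a basis. For $I\subseteq B$ and $J\subseteq
B^{\ast}$, let
\[
t(I,J)=\rk((B-I)\cup J)-|B-I|,
\]
and for arbitrary disjoint sets $I$ and $J$ let
\[
r(I,J)=t(I\cap B,J\cap B^{\ast})+t(J\cap B,I\cap B^{\ast}).
\]
Cut-rank and width are now defined using this function $r$.

\begin{proposition}
\label{transfer}With these definitions $\rho=\lambda$, and Proposition
\ref{axioms} and Lemma \ref{detach} remain true.
\end{proposition}

\begin{proof}
The number $t(I,J)$ is the rank of $J$ in $M/(B-I)$. By the formula for the
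dual rank function, it is also the rank of $I$ in $M^{\ast}/(B^{\ast}-J)$. In
particular, replacing $(M,B)$ by $(M^{\ast},B^{\ast})$ does not affect $r$, the
fundamental graph or the moves.

The bases of the restriction to $S$ are the sets $I\subseteq S$ for which
$I\cup(B-S)$ is a basis of $M$, and its rank function is
$I\mapsto\rk(I\cup(B-S))-|B-S|$. Parts 1 and 3 of Proposition \ref{axioms}
follow directly. Part 4 holds because
\[
r(X,E-X)=\rk(E-X)-|B-X|+\rk(X)-|B\cap X|=\lambda(X),
\]
which does not depend on $B$.

For fixed $X$, the map $I\mapsto r(I,X)$ is the rank function of the direct sum
of
\[
\bigl(M/(B-X)\bigr)|(B^{\ast}-X)\quad\text{and}\quad\bigl(M^{\ast}/(B^{\ast
}-X)\bigr)|(B-X).
\]
When $X$ is replaced by a subset, more elements are contracted from $M$ and
from $M^{\ast}$. An element in the closure of a set remains in its closure
after other elements are contracted, so part 2 holds.

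For Lemma \ref{detach}, suppose $W$ spans $v$ over $X$. By duality we may
assume $v\in B^{\ast}$. Then $v$ lies in the closure of $W\cap B^{\ast}$ in
$M/(B-X)$. Let $W_{0}$ be a maximal subset of $W\cap B^{\ast}$ that is
independent in $M/(B-X)$. Extend $(B-X)\cup W_{0}$ to a basis $B^{\prime}$ of
$M$, using elements of $B\cap X$. Passing from $B$ to $B^{\prime}$ is a move in
$W\cup X$. Now $v\notin B^{\prime}$, and $v$ lies in the closure of
$B^{\prime}-X$. So the fundamental circuit of $v$ avoids $X$, and $v$ has no
neighbor in $X$.
\end{proof}

\subsection{Excluded minors}

For a tree $T$, let $\widehat{T}$ be the planar graph obtained by adding a
vertex adjacent to all of $V(T)$, and let $M(\widehat{T})$ be its cycle
matroid. The edges at the new vertex form a basis. The corresponding
fundamental graph is obtained from $T$ by subdividing every edge once.

\begin{theorem}
\label{matroid}Let $h$ and $k$ be positive integers. Every matroid with
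branch-width at most $k$ and path-width greater than
$15k^{2}(2(k+5)h)^{k+1}$ has a minor isomorphic to $M(\widehat{T}_{h})$ or
$M(\widehat{T}_{h})^{\ast}$.
\end{theorem}

\begin{proof}
Fundamental graphs are bipartite, so the triangle in the proof of Proposition
\ref{tripod} cannot occur. By Proposition \ref{transfer}, all the other
arguments of Sections 3--5 apply unchanged, and so does the proof of the first
assertion of Theorem \ref{bounded}. Hence some minor has a fundamental graph
that is a subdivision of $T_{2h}$.

Color a vertex of $T_{2h}$ red if it belongs to the basis, and blue otherwise.
Every red-blue coloring of $T_{i+j}$ contains a subdivision of $T_{i}$ in which
the vertices of $T_{i}$ are red, or a subdivision of $T_{j}$ in which the
vertices of $T_{j}$ are blue, with ancestry preserved in either case. This is
clear if $ij=0$. Otherwise, if the root is red, apply induction with $(i-1,j)$
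to the two subtrees below it; a blue root is treated symmetrically.

Restrict to such a subdivision of $T_{h}$, and dualize if it is blue. We obtain
a matroid $N$ with a basis $B$ whose fundamental graph $\Gamma$ is a
subdivision of $T_{h}$, in which all the vertices of $T_{h}$ belong to $B$. The
vertices outside $B$ have degree 2, and suppressing them gives another
subdivision $T^{\prime}$ of $T_{h}$. Thus $\Gamma$ is also the fundamental
graph of $M(\widehat{T^{\prime}})$ described above.

In any matroid, if $B^{\prime}$ is a basis then the symmetric difference of $B$
and $B^{\prime}$ induces a subgraph of the fundamental graph with a perfect
matching \cite{Br}. Conversely, if this subgraph has exactly one perfect
matching then $B^{\prime}$ is a basis \cite{Kr}. A forest has at most one
perfect matching, so $B$ and $\Gamma$ determine all the bases of $N$. Hence
$N\cong M(\widehat{T^{\prime}})$. Finally, $\widehat{T}_{h}$ is a minor of
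$\widehat{T^{\prime}}$.
\end{proof}

\begin{corollary}
\label{field}Let $\mathbb{F}$ be a finite field. A minor-closed class of
$\mathbb{F}$-representable matroids has bounded path-width if and only if, for
some $h$, it contains no matroid isomorphic to $M(\widehat{T}_{h})$ or
$M(\widehat{T}_{h})^{\ast}$.
\end{corollary}

\begin{proof}
Geelen, Gerards and Whittle \cite{GGW} proved that for every planar graph $H$,
the $\mathbb{F}$-representable matroids with no minor isomorphic to $M(H)$ have
bounded branch-width. Taking $H=\widehat{T}_{h}$ and applying Theorem
\ref{matroid} proves that the condition is sufficient.

The connectivity function of a binary matroid is the $GF(2)$ cut-rank function
of any of its fundamental graphs \cite{O}. So the common path-width of
$M(\widehat{T}_{h})$ and its dual is the linear rank-width of a subdivision of
$T_{h}$, which tends to infinity with $h$ \cite{AK}. This proves necessity.
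\end{proof}

Corollary \ref{field} is a matroid counterpart of a theorem conjectured by
Seymour and proved by Dang and Thomas \cite{DT} and by Huynh, Joret, Micek and
Wood \cite{HJMW}: 2-connected graphs that exclude an apex-forest and an
outerplanar graph as minors have bounded path-width.

\section{A closing comment}

For fixed $k$ the bound in Theorem \ref{bounded} is polynomial in $h$. It
cannot be sublinear, because $T_{h-1}$ has rank-width at most 1 and linear
rank-width about $h/2$. The exponent $k+1$ arises because each lengthening of a
persistent sequence calls for a new attempt to build the whole tree. For
ordinary graph minors, Groenland, Joret, Nadara and Walczak \cite{GJNW} proved
that a graph of tree-width $k$ with no subdivision of $T_{h}$ has path-width
$O(kh)$. We do not know whether Theorem \ref{bounded} holds with a bound that
is polynomial in both $k$ and $h$.

\begin{thebibliography}{99}

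\bibitem{AK}I. Adler and M. M. Kant\'{e}, Linear rank-width and linear
clique-width of trees, Theoret. Comput. Sci. 589 (2015) 87--98.

\bibitem{BO}M. Boja\'{n}czyk and P. Ohlmann, Graphs of unbounded linear
cliquewidth must transduce all trees, preprint, 2025.

\bibitem{B}A. Bouchet, Graphic presentations of isotropic systems, J. Combin.
Theory Ser. B 45 (1988) 58--76.

\bibitem{Br}R. A. Brualdi, Comments on bases in dependence structures, Bull.
Austral. Math. Soc. 1 (1969) 161--167.

\bibitem{CO}B. Courcelle and S. Oum, Vertex-minors, monadic second-order logic,
and a conjecture by Seese, J. Combin. Theory Ser. B 97 (2007) 91--126.

\bibitem{DT}T. N. Dang and R. Thomas, Minors of two-connected graphs of large
path-width, preprint, 2017.

\bibitem{GGW}J. Geelen, B. Gerards and G. Whittle, Excluding a planar graph
from $GF(q)$-representable matroids, J. Combin. Theory Ser. B 97 (2007)
971--998.

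\bibitem{GKMW}J. Geelen, O. Kwon, R. McCarty and P. Wollan, The grid theorem
for vertex-minors, J. Combin. Theory Ser. B 158 (2023) 93--116.

\bibitem{GHMO}J. P. Gollin, K. Hendrey, D. Mayhew and S. Oum, Obstructions for
bounded branch-depth in matroids, Adv. Comb. 2021, Paper No. 4.

\bibitem{GJNW}C. Groenland, G. Joret, W. Nadara and B. Walczak, Approximating
pathwidth for graphs of small treewidth, ACM Trans. Algorithms 19 (2023),
Article 16.

\bibitem{HJMW}T. Huynh, G. Joret, P. Micek and D. R. Wood, Seymour's conjecture
on 2-connected graphs of large pathwidth, Combinatorica 40 (2020) 839--868.

\bibitem{KK}M. M. Kant\'{e} and O. Kwon, Linear rank-width of
distance-hereditary graphs II. Vertex-minor obstructions, European J. Combin.
74 (2018) 110--139.

\bibitem{KO}D. Kim and S. Oum, Vertex-minors of graphs: a survey, Discrete
Appl. Math. 351 (2024) 54--73.

\bibitem{Kr}S. Krogdahl, The dependence graph for bases in matroids, Discrete
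Math. 19 (1977) 47--59.

\bibitem{KMOW}O. Kwon, R. McCarty, S. Oum and P. Wollan, Obstructions for
bounded shrub-depth and rank-depth, J. Combin. Theory Ser. B 149 (2021) 76--91.

\bibitem{O}S. Oum, Rank-width and vertex-minors, J. Combin. Theory Ser. B 95
(2005) 79--100.

\bibitem{OS}S. Oum and P. Seymour, Approximating clique-width and branch-width,
J. Combin. Theory Ser. B 96 (2006) 514--528.

\bibitem{RS}N. Robertson and P. D. Seymour, Graph minors. I. Excluding a
forest, J. Combin. Theory Ser. B 35 (1983) 39--61.

\bibitem{T}L. Traldi, On the interlace polynomials, J. Combin. Theory Ser. B
103 (2013) 184--208; arXiv:1008.0091.

\end{thebibliography}

\end{document}
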